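\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\vep{\varepsilon}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\bj{\mathbf j}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}

\title{Unbounded pressures and singular densities in dynamical transport with a prescribed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the flat torus, we minimize the kinetic energy plus $\vep$ times the entropy among flows whose initial and final positions have a prescribed joint law. For $\vep=\infty$ this is Brenier's least action principle for the incompressible Euler equations. We prove that in every dimension $d\ge3$ the pressure of this model can be unbounded near an interior point of space-time, although all particles move with bounded speed. For small $\vep$ we prove that the regularizing effects of the entropy are lost when the coupling is prescribed: between positive regular marginals, the optimal density can vanish ($d\geq3$) or blow up ($d\ge5$) at an intermediate time. The examples are solutions of a Vlasov equation which are close to a stable equilibrium at each scale and whose trajectories are global minimizers of the action.
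\end{abstract}

\section{Introduction}

Let $\T^d$ be the flat torus of unit volume, let $T>0$, and let $\gamma$ be a probability measure on $\T^d\times\T^d$. A \emph{flow} is a probability measure $\eta$ on the paths $X\in C([0,T];\T^d)$, and its density $m(t)$ is the law of $X(t)$. We study the problem
\begin{equation}\label{func}
\begin{aligned}
&\min\ \cF_\vep(\eta):=\int\!\!\int_0^T\frac12|\dot X|^2\,dt\,d\eta+\vep\int_0^T\!\!\int_{\T^d}m\log m\,dx\,dt,\\
&\qquad\text{among all flows such that $(X(0),X(T))$ has law $\gamma$.}
\end{aligned}
\end{equation}
We allow $\vep=\infty$, which means that the entropy is replaced by the constraint $m\equiv1$.

If only the two marginals of $\gamma$ are imposed and $\vep<\infty$, this is the Lagrangian form of the problem studied by Porretta \cite{Po} and, on compact manifolds, by Bocchi and Porretta \cite{BP}. In that setting the entropy is a strong regularizer. By \cite{BP}, the optimal density is locally bounded in $(0,T)$ for any $L^1$ marginals, and it is positive and smooth if the marginals are positive and Lipschitz. Upper bounds of this type go back to Lions \cite{Li} and to Lavenant and Santambrogio \cite{LS1}, who also proved in \cite{LS2} that the pressure generated by a constraint $m\le1$ is bounded. All these proofs use that there is one velocity at each point. When $\gamma$ is prescribed, particles with different velocities cross each other, and the arguments do not carry over, as observed in \cite{LS2}.

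The main instance of this difficulty is the case $\vep=\infty$, introduced by Brenier \cite{Br1} as a relaxation of the geodesic problem for incompressible fluids. To each $\gamma$ with uniform marginals corresponds a pressure $p$, unique up to a function of time, such that
\begin{equation}\label{press}
\langle\nabla p,\xi\rangle=\int\!\!\int_0^T\dot X\cdot\frac d{dt}\xi(t,X)\,dt\,d\eta\qquad\forall\xi\in C_c^\infty((0,T)\times\T^d;\R^d)
\end{equation}
for every minimizer $\eta$, see \cite{Br2}. Brenier \cite{Br3} proved that $\nabla p$ is locally a measure, and Ambrosio and Figalli \cite{AF1} improved this to $p\in L^2_{loc}((0,T);BV)$. Much more has been expected, up to semiconcavity in space \cite{Br4,Ba1,CL}. To our knowledge, it has not been decided whether $p$ is even locally bounded. For lack of such a bound, the optimality conditions of \cite{AF2} have to be formulated through a maximal function of $p$.

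Our main result is that the pressure can be unbounded in the physical dimension. For $n\le d$ we set $\varrho_n(t,x):=|t-T/2|+\operatorname{dist}_{\T^n}((x_1,\dots,x_n),0)$.

\begin{theorem}\label{main}
Let $d\ge3$, $T>0$ and $\vep=\infty$. There is a coupling $\gamma$ with uniform marginals such that:
\begin{itemize}
\item[(i)] problem \eqref{func} has a minimizer concentrated on paths with uniformly bounded speed;
\item[(ii)] the pressure is continuous on $\{\varrho_3>0\}$ and, for some $A>0$,
\[
p=A\log\log(1/\varrho_3)+O(1)\qquad\text{as }\varrho_3\to0 .
\]
\end{itemize}
If $d\ge5$, the same holds for another coupling with $\varrho_5$ in place of $\varrho_3$ and with $A<0$. In both cases $p-c(t)\notin L^\infty_{loc}((0,T)\times\T^d)$ for every function $c(t)$.
\end{theorem}

The same construction shows that both the positivity and the boundedness obtained in \cite{BP} fail for \eqref{func}.

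\begin{theorem}\label{main2}
There is $\vep_0>0$ with the following property. If $d\ge3$ and $0<\vep T^2<\vep_0$, there is a coupling $\gamma$ with positive $C^{10}$ marginals such that:
\begin{itemize}
\item[(i)] problem \eqref{func} has a minimizer, and all minimizers have the same density $m$;
\item[(ii)] $m$ is continuous and positive on $\{\varrho_3>0\}$ and, for some $A>0$ and $C>0$,
\[
C^{-1}\le m\,\big(\log(1/\varrho_3)\big)^{A}\le C\qquad\text{for small }\varrho_3 .
\]
\end{itemize}
If $d\ge5$, the same holds for another coupling with $\varrho_5$ in place of $\varrho_3$ and with $A<0$, so that $m\notin L^\infty_{loc}$.
\end{theorem}

We construct a potential $P$, equal to $-p$ or to $\vep\log m$, together with a flow whose paths minimize $\int\frac12|\dot X|^2+P(t,X)\,dt$. The potential varies by a small amount on each dyadic scale around the singular point, and these amounts add up to infinity. There are three obstacles.

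The first is minimality. A path passing at distance $r$ from the singularity must be minimizing for a time much longer than $r$. To first order, this forces the integral of $P$ over a line of space-time to be convex under translations of the line. For $P\sim\alpha\log r$ this integral is a cone, so its convexity is degenerate and the terms of order $\alpha^2$ may destroy it. We therefore let the amplitude decay like $\alpha/\log(1/r)$. This gives just enough strict convexity, and the sum over the scales still diverges.

The second is that the force is not integrable along a ray through the singularity, whereas minimizing paths on a torus cannot be too fast. We choose the shape of $P$ so that the force slows down the fastest particles as they move away. This choice is available from dimension three on.

The third is that the relation between $m$ and $P$ must hold exactly. This amounts to solving the kinetic Euler equation, or an equation of Vlasov--Benney type, with singular data. These equations lose one derivative and are ill-posed in general, see \cite{Ba2}. Following an idea of Han-Kwan and Rousset \cite{HR}, we recover the derivative by averaging in the velocity, near a profile which is stable in the sense of Penrose. We need a version in H\"older spaces, uniform over all scales, which is proved in the Appendix. Dispersive estimates along perturbed characteristics are also used in \cite{HNR}.

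Some questions are left open. We do not treat $d\le2$, and our pressure belongs to $L^q(0,T;L^\infty)$ for every $q<\infty$. Our couplings are not induced by maps; see Remark \ref{diffeo} for what follows in that case.

\section{Notations and setting of the problem}

Until Section \ref{sec6} we work in $\R^d$ with $d\in\{3,5\}$ and $t\in[-1,1]$. The singularity is placed at the origin and is smoothed at a scale $\delta\in(0,\frac14)$. We set
\[
r=r(t,x):=(\delta^2+t^2+|x|^2)^{1/2},\qquad \theta(s):=\frac1{\log(e+1/s)} .
\]
The function $\theta$ is increasing, $\theta\le1$, and $\theta(s')\le\theta(s)(1+\log(s'/s))$ for $s\le s'$. Hence $\theta(s)^ns^{-j}$ is decreasing up to a constant factor when $j\ge1$, and
\begin{equation}\label{theta}
\int_s^\infty\frac{\theta(\tau)^n}{\tau^{1+j}}\,d\tau\le C\frac{\theta(s)^n}{s^j},\qquad
\int_0^s\frac{\theta(\tau)^2}{\tau}\,d\tau\le C\theta(s)\quad(s\le10).
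\end{equation}
Constants never depend on $\delta$, nor on the small amplitude $\alpha$ introduced below, and $\approx$ denotes equality up to such constants. We write $d\omega$ for the uniform probability on a sphere. A function or vector field is \emph{radial} if it is invariant under $O(d)$.

The following sufficient condition for optimality is classical for $\vep=\infty$, see \cite{Br1,AF2}.

\begin{lemma}\label{verif}
Let $P$ be a Borel function on $[0,T]\times\T^d$, continuous in $x$ for a.e.\ $t$, with $\int_0^T\sup_x|P|\,dt<\infty$. Let $\eta$ be concentrated on paths which minimize $\int\frac12|\dot X|^2+P(t,X)\,dt$ between their endpoints, and let $\gamma$ be the law of these endpoints.
\begin{itemize}
\item[(i)] If $m\equiv1$, then $\eta$ minimizes $\cF_\infty$ and $p=-P$.
\item[(ii)] If $m$ is a constant multiple of $e^{P/\vep}$, then $\eta$ minimizes $\cF_\vep$ and every minimizer has density $m$.
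\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal K$ denote the kinetic energy. If $\eta'$ has the same coupling and has density $m'$, then
\[
\mathcal K(\eta)+\iint Pm\le\mathcal K(\eta')+\iint Pm' .
\]
In case (i) this gives minimality. Taking for $\eta'$ the law of $X+s\xi(t,X)$, so that $m'=1-s\dv\xi+O(s^2)$, and differentiating at $s=0$, we obtain \eqref{press} with $p=-P$. In case (ii) the inequality reads $\cF_\vep(\eta)+\vep\iint m'\log(m'/m)\le\cF_\vep(\eta')$.
\end{proof}

We will use twice the Riccati equation for Jacobi fields.

\begin{lemma}\label{ricc}
Let $s>0$, and let $\varpi$ be either the constant $\nu$ or the function $\nu\theta$, with $\nu$ smaller than a universal constant. Let $Q(t)$ be a piecewise continuous matrix with $|Q(t)|\le\varpi(s+t)(s+t)^{-2}$ on $[0,1]$. Then the solution of $Y''=QY$, $Y(1)=0$, $Y'(1)=-I$ is $Y=(1-t)J$, where $J'=SJ$, $J(1)=I$ and
\begin{equation}\label{riceq}
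S(t)=-\frac1{(1-t)^2}\int_t^1(1-\tau)^2(Q-S^2)\,d\tau,\qquad |S(t)|\le C\,\frac{\varpi(s+t)}{s+t}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{theta}, the integral equation defines a contraction on the set of matrices satisfying this bound. Its solution satisfies $S'+S^2-2S/(1-t)=Q$, which is the equation for $(1-t)J$.
\end{proof}

\section{The optimality system}

Minimizing paths solve $\ddot X=\nabla P(t,X)$. In view of Lemma \ref{verif}, we look for a solution $f(t,x,v)\geq0$ of
\begin{equation}\label{opsys}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\nabla P,\\
m=e^{\kappa P},
\end{cases}
\end{equation}
where $\kappa\ge0$ corresponds to $1/\vep$. Here $m$, $\bj$, $R$ denote the integrals in $v$ of $f$, $vf$, $v\otimes vf$, so that
\begin{equation}\label{mom}
\partial_tm+\dv\bj=0,\qquad\partial_t\bj+\dv R=mE .
\end{equation}
Our datum at $t=0$ will be even in $v$, so it is enough to solve for $t\in[0,1]$ and reflect. We perturb the radial probability density $F(v)$ which is proportional to $\exp(-1/(1-|v|^2))$ for $|v|<1$ and vanishes elsewhere.

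\subsection{The linearized operator}

Let $\cD$ be the space of smooth radial functions supported in the closed unit ball. The marginal of $G\in\cD$ is $\tilde G(u):=\int_{\{v_1=u\}}G$. Since $d$ is odd, $G=(-\frac1{2\pi u}\frac d{du})^{(d-1)/2}\tilde G$, and $G\mapsto\tilde G$ is a bijection onto the smooth even functions supported in $[-1,1]$. We define
\[
(K_GU)(t,x):=\int_0^t\!\!\int\nabla U(s,x-(t-s)v)\cdot\nabla G(v)\,dv\,ds,\qquad D_G(c):=\int\frac{\tilde G'(u)}{u-c}\,du .
\]
On vector fields, $K_G$ acts componentwise. At the spatial frequency $k\neq0$ it is a convolution in time, and the integral of its kernel against $e^{i|k|ct}$, $\operatorname{Im}c>0$, equals $D_G(c)$. We call $D_G$ the symbol of $K_G$. Symbols multiply under composition.

Set $D:=D_F$ and $\kappa_0:=|D(0)|$. \emph{From now on we fix $\kappa=0$ or $\kappa>\kappa_0$.}

\begin{lemma}\label{inverse}
There is an operator $\cS=s_0\,\mathrm{Id}+K_G$, with $s_0\in\R$ and $G\in\cD$, whose symbol is $1/D-c^2$ if $\kappa=0$, and $1/(\kappa+D)$ if $\kappa>\kappa_0$.
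\end{lemma}

\begin{proof}
The function $D$ is smooth on the closed upper half-plane, and
\[
D(c)=\int\frac{-u\tilde F'(u)}{c^2-u^2}\,du,\qquad\operatorname{Im}D(u+i0)=\pi\tilde F'(u).
\]
Here $-u\tilde F'$ is a probability density, positive for $0<|u|<1$. Thus $D$ is real only for imaginary $c$, where $D(0)\le D<0$, and for real $|c|\ge1$, where $D>0$. So $\kappa+D$ has no zeros. Moreover $D=c^{-2}+O(c^{-4})$ at infinity.

The required symbol $\Sigma$ is therefore holomorphic on the Riemann sphere minus $[-1,1]$, smooth up to the cut, even, and real on $\R\setminus[-1,1]$. By Cauchy's formula, $\Sigma=\Sigma(\infty)+D_G$, where $\tilde G'$ is the odd function $\pi^{-1}\operatorname{Im}\Sigma(u+i0)$.
\end{proof}

\subsection{A singular solution of the linearized system}

We superpose plane waves with speeds $c\in(-1,1)$, in the manner of van Kampen \cite{vK}. The weight $h(c)$ is selected with the help of
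\[
\Lambda(z):=\mathrm{p.v.}\!\int_{S^{d-1}}\frac{\omega_1}{\omega_1-z}\,d\omega=
\begin{cases}1-z\artanh z,&d=3,\\ 1-\frac32z^2-\frac32z(1-z^2)\artanh z,&d=5,\end{cases}\qquad|z|<1 .
\]

\begin{lemma}\label{profile}
There are numbers $1<V_1<V_2<2$ with $V_1\le1.05$, and even functions $h_0,h_1\in C_c^\infty(-1,1)$, such that $h:=h_0+h_1$ has the following properties.
\begin{itemize}
\item[(a)] $\bar h:=\int h$ is positive if $d=3$ and negative if $d=5$.
\item[(b)] $\int h(c)\Lambda(c/V_1)\,dc<0<\int h(c)\Lambda(c/V_2)\,dc$.
\item[(c)] $h_0\ge0$, $h_0(0)>0$, and $\int_{S^{d-1}\cap y^\perp}h_1(\omega\cdot v)\,\omega\otimes\omega\,d\omega\ge0$ for all $y\ne0$ and $|v|\le V_2$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to find $h_1$, since (a) and (b) persist when a small $h_0$ is added. If $d=3$, take $h_1\ge0$ concentrated near $\pm0.95$, with $V_1=1.05$ and $V_2=1.9$.

If $d=5$, then $\Lambda$ is continuous on $[-1,1]$ and
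\[
\Lambda(0.85)=-0.528\ldots,\quad\Lambda(1)=-0.5,\quad\Lambda\big(\tfrac{0.85}{1.01}\big)=-0.514\ldots,\quad\Lambda\big(\tfrac1{1.01}\big)=-0.548\ldots
\]
On $(0,1)$, let $h_1$ be a bump of mass $1$ supported in $[0.849,0.851]$ minus a bump of mass $1.02$ supported in $[0.999,1)$. Then (a) holds. Property (b) holds with $V_2=1.01$ if the bumps are concentrated enough at $0.85$ and at $1$, and if $V_1$ is close enough to $1$.

Let $w\le1.01$ be the length of the projection of $v$ on $y^\perp$. On $y^\perp$, the eigenvalues of the matrix in (c) are positive multiples of
\[
\int_0^1h_1(wz)\,z^2(1-z^2)^{1/2}\,dz\qquad\text{and}\qquad\int_0^1h_1(wz)\,(1-z^2)^{3/2}\,dz .
\]
The negative bump contributes only if $w\ge0.999$, at points $z\ge0.989$, where the two weights are at most $0.15$ and $0.004$. In that case the positive bump contributes at $z\in[0.84,0.852]$, where the weights are at least $0.36$ and $0.14$. This proves (c).
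\end{proof}

We fix $\beta>0$ such that $1<V_1-2\beta$ and $V_1<V_2-2\beta$, and such that (b) remains true when $V_1,V_2$ are moved by at most $2\beta$. For a function $q$ on $\R$ we set
\[
\Psi[q](t,x):=\iint q(\omega\cdot x-ct)\,h(c)\,dc\,d\omega,\qquad B[q](x):=\int q(\omega\cdot x)\,(d\;\omega\otimes\omega-I)\,d\omega .
\]
Let
\[
\psi_a(\sigma):=\log(\sigma^2+a^2),\qquad q_0:=\int_\delta^1\psi_a\,d\mu(a),\qquad d\mu(a):=\theta(a)^2\frac{da}a .
\]
We cut off $q_0$ and correct its moments in $\frac12\le|\sigma|\le1$. This gives a smooth even $q$, supported in $[-1,1]$, with $\int\sigma^jq=0$ for $0\le j\le d-1$. Since $\mu$ has bounded mass, we can arrange that $q-q_0$ is locally bounded and has bounded derivatives of all positive orders, uniformly in $\delta$. We define
\[
\Psi:=\Psi[q],\qquad B:=B[q].
\]
The law of $\omega_1$ has a polynomial density of degree $d-3$ on $[-1,1]$. Hence the moment conditions give $\Psi=0$ for $|x|\ge1+|t|$, and $B=0$ for $|x|\ge1$.

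\begin{lemma}\label{Psi}
For $|t|\le1$ the following estimates hold.
\begin{itemize}
\item[(i)] $|\nabla^j\Psi|\le C_j\theta(r)r^{-j}$ for $j\ge1$. The same bound, with $r=r(0,x)$, holds for $|\nabla^jB|$ and $j\ge0$.
\item[(ii)] $|\Psi-2\bar h\log\theta(r)|\le C$.
\item[(iii)] If $t>0$ and $\big||x|/t-V_i\big|\le2\beta$, with $i\in\{1,2\}$, then $(-1)^i\frac x{|x|}\cdot\nabla\Psi\ge-C\theta(r)^2/r$.
\item[(iv)] If $|v|\le V_2$ and $r_0=r(0,y)$, then
\[
\int_{-1}^1(1-|t|)^2\,\nabla^2\Psi(t,y+tv)\,dt\ge\Big(\frac{\theta(r_0)^2}{Cr_0}-C\Big)I .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $|x|,|y|\le4$. The contribution of $q-q_0$ is then harmless, so we consider $q_0$. With $s=|t|+|x|+a$, we claim that
\begin{equation}\label{block}
|\Psi[\psi_a]-2\bar h\log s|\le C,\qquad|\nabla^j\Psi[\psi_a]|\le C_js^{-j}\quad(j\ge1).
\end{equation}
By homogeneity we may take $s=1$. The claim is clear if $a$ is bounded below. If $|t|$ is bounded below, we move the derivatives onto $h$. In the remaining case $|x|$ is bounded below and $|t|\le|x|/2$. Then the singularity $\omega\cdot x=ct$ stays away from the poles, and near it we move the derivatives onto the density of $\omega\cdot x/|x|$.

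The same argument gives $|\nabla^jB[\psi_a]|\le C_j(|x|+a)^{-j}$ for $j\ge0$. As $B[\psi_a](0)=0$, we also have $|B[\psi_a]|\le C|x|/(|x|+a)$. Integrating in $d\mu$ and using \eqref{theta} we get (i). We get (ii) as well, because $\int_r^1\log a\,d\mu=\log\theta(r)+O(1)$ for $r\le1$.

In the region considered in (iii), $x\cdot\nabla\Psi[\psi_a]$ converges to $2\int h(c)\Lambda(ct/|x|)\,dc$, uniformly as $a/t\to0$. So it has the required sign when $a\le t/C$. By \eqref{block} and \eqref{theta}, the remaining values $a\ge\max(\delta,t/C)$ contribute at most $C\theta(r)^2/r$ to the gradient.

For (iv), fix $\omega$ and write $\sigma=\omega\cdot y$, $u=\omega\cdot v$. By dominated convergence and a residue computation,
\[
\int_{-N}^N\!\int\psi_a''(\sigma+t(u-c))h(c)\,dc\,dt=\int h\Big(u-\frac zN\Big)\frac{\psi_a'(\sigma+z)-\psi_a'(\sigma-z)}z\,dz\ \longrightarrow\ \frac{4\pi a\,h(u)}{\sigma^2+a^2}
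\]
as $N\to\infty$. Therefore
\[
\int_\R\nabla^2\Psi[\psi_a](t,y+tv)\,dt=\int\frac{4\pi a}{(\omega\cdot y)^2+a^2}\,h(\omega\cdot v)\,\omega\otimes\omega\,d\omega .
\]
The one-dimensional Poisson kernel is the marginal of the Poisson kernel $\Pi_a$ of $\R^d$. So the contribution of $h_1$ is a positive multiple of
\[
\int\frac{\Pi_a(y-y')}{|y'|}\int_{S^{d-1}\cap(y')^\perp}h_1(\omega\cdot v)\,\omega\otimes\omega\,d\omega\,dy'\ \ge0 .
\]
The contribution of $h_0$ is nonnegative, and it is at least $(Ca)^{-1}I$ if $a\ge|y|$. If $r_0\le\frac12$, the values $a\in[r_0,2r_0]$ thus give $\theta(r_0)^2/(Cr_0)$.

Since $r(t,y+tv)\approx r_0+|t|$, restricting to $|t|\le1$ and inserting the weight $(1-|t|)^2$ costs at most $C\log(1/r_0)$. This is absorbed by changing the constants. If $r_0>\frac12$, (iv) follows from (i).
\end{proof}

We now find the initial datum which generates $\Psi$. Let
\[
H(u):=\mathrm{p.v.}\!\int\frac{h(u)\tilde F'(c)+\tilde F'(u)h(c)}{c-u}\,dc+\kappa\big(h(u)-\bar h\tilde F(u)\big).
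\]
This function is smooth, even and supported in $[-1,1]$, and $\int H=0$ by antisymmetry. Hence there is $\Gamma\in\cD$ with $(d-1)\tilde\Gamma''=H$. We set
\[
g(x,v):=B(x):\nabla^2\Gamma(v).
\]
Near $u=\pm1$, $H$ is a combination of $\tilde F$ and $\tilde F'$ with smooth coefficients. The explicit form of $F$ then gives
\begin{equation}\label{sqrt}
|\nabla^2\Gamma|\le C\sqrt F .
\end{equation}

\begin{lemma}\label{linear}
Let $E$ be a compactly supported radial field, continuous together with three space derivatives, and let $\alpha,\Psi_*\in\R$. Let $f^1$ solve
\begin{equation}\label{lin}
\partial_tf^1+v\cdot\nabla_xf^1+E\cdot\nabla F=0,\qquad f^1(0)=\kappa\alpha\big(\Psi(0,\cdot)-\Psi_*\big)F+\alpha g .
\end{equation}
Then its moments satisfy $\nabla m^1=\alpha(\kappa+K_F)\nabla\Psi-K_FE$. If $\kappa=0$, we also have $\dv R^1+\cS\nabla m^1=\alpha\nabla\Psi$.
\end{lemma}

\begin{proof}
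The marginal of $(d\;\omega\otimes\omega-I):\nabla^2\Gamma$ in the direction $\omega$ is $H$. So the free transport of $\kappa\Psi(0,\cdot)F+g$ has density
\[
\iint q(\omega\cdot x-ut)\,(H+\kappa\bar h\tilde F)(u)\,du\,d\omega .
\]
This equals $(\kappa+K_F)\Psi$, because integrating in $s$ in the definition of $K_F$ gives
\[
K_F\Psi=\iiint\frac{q(\omega\cdot x-ct)-q(\omega\cdot x-ut)}{u-c}\,\tilde F'(u)h(c)\,du\,dc\,d\omega .
\]
The field $E=\nabla P$ contributes $-K_FP$ to $m^1$, and the first identity follows.

Let $\kappa=0$. If $E=\alpha\nabla\Psi$, then $m^1=0$. So $\bj^1$ is radial and divergence free, hence zero, and the momentum equation gives $\dv R^1=\alpha\nabla\Psi$. By linearity, it remains to show that $\dv R^1+\cS\nabla m^1=0$ for zero initial datum and any radial $E$. The map $E\mapsto\nabla m^1$ has symbol $-D$, and $E\mapsto\dv R^1$ has symbol
\[
-\int\frac{u^2\tilde F'(u)}{u-c}\,du=1-c^2D=\Big(\frac1D-c^2\Big)D .\qedhere
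\]
\end{proof}

\section{Bounds along the characteristics}

Let $F_*$ be a smooth radial probability density, positive for $|v|\le1$ and supported in $|v|\le V_1-\beta$. Let $\chi$ be a radial cut-off, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. For a small amplitude $\alpha>0$, our initial datum is
\begin{equation}\label{f0}
f_0:=e^{\kappa\alpha\Psi(0,x)}\,\frac{F+\alpha g+\zeta F_*}{1+\zeta},\qquad\zeta(x):=C_1\alpha^2\chi(x)\,\theta(r(0,x))^2 .
\end{equation}
By \eqref{sqrt}, Lemma \ref{Psi}(i) and Young's inequality, $f_0\ge0$ if $C_1$ is large. Moreover $f_0$ is even in $v$, invariant under $O(d)$, and equal to $F$ for $|x|\ge2$. Its density is $e^{\kappa\alpha\Psi(0,x)}$.

For functions on $[0,1]\times\R^d$ we use the scaled H\"older norms
\[
|U|_{j;t,x}:=\big\|U(t,x+r\,\cdot)\big\|_{C^{j,1/2}(\{|\cdot|<1/2\})},\qquad\|U\|_{j,n}:=\sup_{t,x}\frac{r}{\theta(r)^n}\,|U|_{j;t,x},
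\]
where $r=r(t,x)$. Let $\cC$ be the set of continuous radial fields $E$ which vanish for $|x|\ge2+2t$ and satisfy
\begin{equation}\label{C}
\|E-\alpha\nabla\Psi\|_{10,1}\le\alpha,\qquad\|E-\alpha\nabla\Psi\|_{1,2}\le\alpha^{3/2}.
\end{equation}
The first bound will close the fixed point argument, and the second one will give minimality. \emph{All statements below hold for $\alpha$ small enough, independently of $\delta$.}

\begin{lemma}\label{Kbound}
For $G\in\cD$, the operator $K_G$ is bounded for each norm $\|\cdot\|_{j,n}$.
\end{lemma}

\begin{proof}
We have $K_GU(t)=\int_0^tN_\tau*U(t-\tau)\,d\tau$, where $N_\tau=\tau^{-d-1}(\Delta G)(\cdot/\tau)$ has zero mean and is supported in $|x|\le\tau$. Fix $(t,x)$ and rescale so that $r(t,x)=1$.

For $\tau\le\frac1{10}$ only points with $r\approx1$ are involved. If $U'$ is a derivative of $U$ of order at most $j$, then $|N_\tau*U'|\le C\tau^{-1/2}[U']_{1/2}$ and $|\nabla N_\tau*U'|\le C\tau^{-3/2}[U']_{1/2}$. The H\"older bound follows from $\int_0^\infty\tau^{-1/2}\min(1,s/\tau)\,d\tau=4s^{1/2}$.

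For $\tau>\frac1{10}$ we put all derivatives on $N_\tau$. We conclude because $\theta$ is increasing and $1/r$ is locally integrable in space-time, uniformly in $\delta$.
\end{proof}

\subsection{Global bound on the speed}

\begin{lemma}\label{speed}
Let $E\in\cC$ and $\ddot X=E(t,X)$ on $[0,1]$.
\begin{itemize}
\item[(i)] If $|\dot X(0)|\le V_1-\beta$, then $|\dot X|\le V_1$ on $[0,1]$.
\item[(ii)] If $|\dot X(t_1)|\le V_2-\beta$ for some $t_1$, then $|\dot X(0)|\le V_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y=X(0)$ and $r_0=r(0,y)$. Since $(X-t\dot X)'=-tE$ and $|E|\le C\alpha/r$, we have
\[
|X-t\dot X-y|\le C\alpha t .
\]
Consider a time at which $|\dot X|\in[V_i-\beta,V_i]$. Then $r(t,X)\approx r_0+t$. If $t\le2r_0/\beta$, we only use $|\ddot X|\le C\alpha/r_0$. If $t>2r_0/\beta$, then $|X/t-\dot X|\le\beta$. Hence $X\cdot\dot X>0$ and $|X|/t$ is within $2\beta$ of $V_i$. As $E$ is radial, Lemma \ref{Psi}(iii) and \eqref{C} give
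\[
(-1)^i\frac d{dt}|\dot X|\ge-C\alpha\,\frac{\theta(t)^2}t .
\]
Over their respective time ranges, both bounds have integral at most $C\alpha<\beta$. So the speed cannot cross $[V_1-\beta,V_1]$ upwards, nor $[V_2-\beta,V_2]$ downwards.
\end{proof}

\subsection{Local bounds on the moments}

The moments of $f$ have one more derivative than the field. We first state this fact for particles which start from a ball $b$ times smaller than the time of flight. The proof is in the Appendix. We write $\|\cdot\|_j$ for the norm of $C^{j,1/2}(\R^d)$.

\begin{lemma}\label{aver}
There is $\nu_0>0$ such that the following holds for $b\ge1$ and $\nu\le\nu_0$. Let $E(\sigma,z)$ vanish for $\sigma<1/b$, be continuous for $1/b\le\sigma\le1$, and satisfy $\|\sigma E(\sigma,\sigma\,\cdot)\|_{10}\le\nu$. Let $\varphi(w,v)$ be smooth and supported in $|w|,|v|\le4$, and let $\vartheta(v)$ be a monomial of degree at most $2$. For $\lambda\in[0,1]$ let
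\[
Z''=\lambda E(\sigma,Z),\qquad Z(0)=w/b,\qquad Z'(0)=v,
\]
and let $M_\lambda$ be the density of the image of $\vartheta(Z'(1))\varphi\,dw\,dv$ under $Z(1)$. Set $\dot M:=\partial_\lambda M_\lambda|_{\lambda=0}$. Then
\begin{gather*}
\|M_0\|_{11}\le C,\qquad\|M_1-M_0\|_{11}+\|\dot M\|_{11}\le C\nu b^{5/2},\\
\|M_1-M_0-\dot M\|_{11}\le C\nu^2b^5,\qquad\|M_1-M_0-\dot M\|_2\le C\nu^2b^{1/2},
\end{gather*}
where $C$ is a constant times a fixed $C^N$ norm of $\varphi$.
\end{lemma}

\begin{proposition}\label{moments}
Let $E\in\cC$ and let $f$ solve the first equation of \eqref{opsys} with datum \eqref{f0}. Fix $(t,x)$ and set $r=r(t,x)$ and $\nu=\alpha\theta(r)$. Let $f^1$ solve \eqref{lin}, where $\Psi_*$ is the value of $\Psi(0,\cdot)$ on the sphere of radius $r$. For a monomial $\vartheta$ of degree at most $2$, write
\[
e^{-\kappa\alpha\Psi_*}\int\vartheta f\,dv=\int\vartheta F\,dv+U^1+U^2,\qquad U^1:=\int\vartheta f^1\,dv .
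\]
Then $|U^1|_{11;t,x}\le C\nu$, $\ |U^2|_{11;t,x}\le C\nu^{11/10}$ and $\ |U^2|_{2;t,x}\le C\nu^2$.
\end{proposition}

\begin{proof}
Let $L_i=2^i\delta$, $i\ge0$. Take a dyadic partition of unity $\chi_i(y)$, with $\chi_i$ supported where $L_i/2\le r(0,y)\le2L_i$. Consider the trajectories which start in the support of $\chi_i$ with speed at most $V_1-\beta$, either free or driven by $E$. By Lemma \ref{speed}(i) they satisfy $r(s,X(s))\approx L_i+s$. Hence only the indices with $L_i+t\approx r$ contribute to the norms at $(t,x)$.

For such an index, we may cut off $E$ outside the region $r(s,\cdot)\approx L_i+s$. We set $E=0$ for $-L_i\le s<0$ and use the variables
\[
\sigma=\frac{L_i+s}{L_i+t},\qquad z=\frac{X}{L_i+t},\qquad w=\frac y{L_i}-v,\qquad b_i=\frac{L_i+t}{L_i}\approx\frac r{L_i}.
\]
The field $(L_i+t)E$ satisfies the assumptions of Lemma \ref{aver} with $C\nu$ in place of $\nu$. The $i$-th piece contributes $b_i^{-d}M_1(\cdot/(L_i+t))$ to the moment.

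On the support of $\chi_i$, Lemma \ref{Psi}(i) gives $\alpha|\Psi(0,y)-\Psi_*|\le C\nu\log(2b_i)$. Therefore
\[
e^{-\kappa\alpha\Psi_*}\chi_if_0=\varphi^0+\varphi^1+\varphi^2,\qquad\varphi^0=\chi_iF,\qquad\varphi^1=\chi_if^1(0),
\]
and in the variables $(w,v)$ these three terms have $C^N$ norms at most $C$, $C\nu b_i^{1/8}$ and $C\nu^2b_i^{1/8}$. Up to the factor $b_i^{-d}$, the piece contributes $\dot M[\varphi^0]+M_0[\varphi^1]$ to $U^1$, and
\[
(M_1-M_0-\dot M)[\varphi^0]+(M_1-M_0)[\varphi^1]+M_1[\varphi^2]
\]
to $U^2$. Note that $\min(\nu b^{5/2},\nu^2b^5)\le\nu^{11/10}b^{11/4}$. So each of the three claimed bounds holds for the $i$-th piece with an additional factor $b_i^{11/4-d}$. These factors have a bounded sum because $d\ge3$.
\end{proof}

\section{Existence and minimality of regular flows}

For $E\in\cC$, let $P$ be the radial potential of $E$ which vanishes for $|x|\ge4$. Integrating the second bound of \eqref{C} along rays and using Lemma \ref{Psi}(ii), we get
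\begin{equation}\label{Pest}
|P-2\alpha\bar h\log\theta(r)|\le C\alpha,\qquad\text{hence}\qquad\int_0^1\sup_x|P|\,dt\le C\alpha .
\end{equation}

\begin{theorem}\label{exist}
There is $E\in\cC$ such that the solution $f$ with datum \eqref{f0} satisfies $m=e^{\kappa P}$ on $[0,1]\times\R^d$.
\end{theorem}

\begin{proof}
Given $E\in\cC$ and the corresponding $f$, we have $m>0$ by Proposition \ref{moments}. We set
\[
\cT E:=\frac{\dv R+\cS\nabla m}m\quad\text{if }\kappa=0,\qquad\cT E:=\cS\Big(\frac{\nabla m}m+K_FE\Big)\quad\text{if }\kappa>\kappa_0 .
\]
This field is radial. Since all speeds are less than $2$, we have $f=F$ and $\cT E=0$ for $|x|\ge2+2t$.

Denote by $m^2$, $R^2$ the remainders $U^2$ of Proposition \ref{moments}. If $\kappa=0$, Lemma \ref{linear} gives
\[
\cT E-\alpha\nabla\Psi=\frac{(1-m)\alpha\nabla\Psi+\dv R^2+\cS\nabla m^2}m .
\]
If $\kappa>\kappa_0$, it gives
\[
\cT E-\alpha\nabla\Psi=\cS\Big(\frac{\nabla m}m-\nabla m^1\Big),\qquad\frac{\nabla m}m-\nabla m^1=\frac{\nabla m^2-(m^1+m^2)\nabla m^1}{1+m^1+m^2}.
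\]
The left side of the last identity does not depend on $\Psi_*$, so near each point we may use the corresponding value of $\Psi_*$. In both cases, Proposition \ref{moments} and Lemma \ref{Kbound} yield
\[
\|\cT E-\alpha\nabla\Psi\|_{10,1}\le C\alpha^{11/10},\qquad\|\cT E-\alpha\nabla\Psi\|_{1,2}\le C\alpha^2 .
\]
Thus $\cT$ maps $\cC$ into itself.

The set $\cC$ is convex and closed under uniform convergence. For fixed $\delta$, uniform convergence in $\cC$ implies that of nine space derivatives, so $\cT$ is continuous. The fields $\cT E$ are also uniformly Lipschitz in $(t,x)$. Indeed, the Vlasov equation bounds the time derivatives of $m$, $\nabla m$ and $\nabla R$, and $K_GU$ is Lipschitz in time when $U$ has two bounded space derivatives. By Schauder's theorem, $\cT$ has a fixed point $E$.

If $\kappa>\kappa_0$, we apply $\kappa+K_F$ to $E=\cT E$ and obtain $\kappa E=\nabla\log m$, which is the claim. If $\kappa=0$, then \eqref{mom} and $E=\cT E$ give
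\[
\partial_t^2m+\cS\Delta m=0,\qquad m(0)=1,\qquad\partial_tm(0)=0 .
\]
At each spatial frequency, this is a linear Volterra equation with zero data for the Fourier transform of $m-1$. Hence $m\equiv1$.
\end{proof}

We extend $E$ and $P$ to $[-1,1]$ as even functions of time.

\begin{proposition}\label{minimal}
Let $E\in\cC$. Every solution of $\ddot X=E(t,X)$ with $|\dot X(0)|\le V_1-\beta$ minimizes $\int_{-1}^1\frac12|\dot X|^2+P(t,X)\,dt$ among all paths in $\R^d$ with the same endpoints.
\end{proposition}

\begin{proof}
Call $\bar X$ the given solution and $x_\pm=\bar X(\pm1)$. Let $W(y)$ be the least action of paths joining $x_-$ to $x_+$ with $X(0)=y$.

\textbf{Step 1.} Since $|\nabla^2P|\le C\alpha/t^2$, Hardy's inequality shows that the action is uniformly convex once $X(0)$ and $X(\pm1)$ are fixed. (Hardy's inequality is used in the same way in \cite{Br4}.) So the minimizer $X$ is the only critical path with these three values, and it depends on $y$ in a $C^1$ way. Hence $W\in C^2$ and $\nabla W=\dot X(0^-)-\dot X(0^+)$. The critical points of $W$ correspond to the solutions of $\ddot X=E$ which join $x_-$ to $x_+$.

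\textbf{Step 2.} We claim that $\nabla^2W(y)>0$ at each critical point such that $v=\dot X(0)$ satisfies $|v|\le V_2$. Let $r_0=r(0,y)$ and $s=r_0+|t|$. By a continuity argument, $|\dot X|\le3$ for $|t|\le r_0/10$. It follows that, for all $t$, we have $r(t,\cdot)\ge s/C$ on the segment joining $X(t)$ to $y+tv$. Consequently
\[
|\nabla^2P(t,X)|\le C\alpha\frac{\theta(s)}{s^2},\qquad|X(t)-y-tv|\le C\alpha\,\theta(s)\,s\log\frac{2s}{r_0}.
\]
We apply Lemma \ref{ricc} with $Q=\nabla^2P(t,X)$. The half $[0,1]$ contributes $-Y'(0)Y(0)^{-1}=I-S(0)$ to $\nabla^2W$, and the other half is symmetric. Thus
\[
\nabla^2W(y)=2I+\int_{-1}^1(1-|t|)^2\big(\nabla^2P(t,X)-S^2\big)\,dt,\qquad|S|\le C\alpha\frac{\theta(s)}s .
\]
Set $e_0=\theta(r_0)^2/r_0$. The term $S^2$ contributes $O(\alpha^2e_0)$. Replacing $P$ with $\alpha\Psi$ costs $O(\alpha^{3/2}e_0)$, by \eqref{C}. Replacing then $X$ with $y+tv$ costs at most
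\[
C\alpha^2\int_{r_0}^\infty\frac{\theta(s)^2}{s^2}\log\frac{2s}{r_0}\,ds\le C\alpha^2e_0 .
\]
By Lemma \ref{Psi}(iv) we conclude that
\[
\nabla^2W(y)\ge\big(2-C\alpha+(\alpha/C-C\alpha^{3/2})\,e_0\big)I>0 .
\]

\textbf{Step 3.} By \eqref{Pest}, $W$ differs by at most $C\alpha$ from the convex function $\frac12|y-x_-|^2+\frac12|x_+-y|^2$. By Lemma \ref{speed}(i), $W(\bar X(0))\le V_1^2+C\alpha$. Hence, for some $C'$, the segment joining $\bar X(0)$ to a global minimum point of $W$ lies in one component $\Omega$ of the bounded open set $\{W<V_1^2+C'\alpha\}$.

The path associated with a critical point in $\Omega$ satisfies $\int_{-1}^1|\dot X|^2\le2V_1^2+C\alpha$. So its speed is at most $V_2-\beta$ at some time, and Lemma \ref{speed}(ii) gives $|\dot X(0)|\le V_2$. By Step 2, all critical points in $\Omega$ are nondegenerate local minima. Their basins for the gradient flow of $W$ are open and form a partition of the connected set $\Omega$. Hence there is only one of them, and $\bar X(0)$ is a global minimum point.
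\end{proof}

\section{Convergence to a singular flow}\label{sec6}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Fix $d\in\{3,5\}$, $\kappa$ and a small $\alpha$. Let $(f_\delta,P_\delta)$ be given by Theorem \ref{exist}, extended by $f_\delta(-t,x,v)=f_\delta(t,x,-v)$. For $|x|\ge4$ we have $f_\delta=F$ and $P_\delta=0$, so we may regard them as defined on the torus of side $L=100$.

Let $\eta_\delta$ be the law of the trajectories on $[-1,1]$ when $(X(0),\dot X(0))$ has density proportional to $f_0$. Its density at time $t$ is a constant multiple of $e^{\kappa P_\delta(t)}$, and all speeds are at most $V_1$. These trajectories are also minimizing on the torus. Indeed, a competitor with no larger action has length less than $3$, by \eqref{Pest}. Lifted to $\R^d$ from the same starting point, the two paths have the same final point, and together they meet at most one copy of the ball $|x|\le4$. So Proposition \ref{minimal} applies.

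We now let $\delta\to0$. Away from the origin, $P_\delta$ and its first eleven space derivatives are locally bounded, and so are all moments of $f_\delta$. If $\kappa>0$, then $\partial_te^{\kappa P_\delta}=-\dv\bj_\delta$. If $\kappa=0$, then $\bj_\delta$ is radial and divergence free, hence zero. In this case $\nabla P_\delta=\dv R_\delta$, and $\partial_tR_\delta$ is the divergence of a bounded tensor. In both cases, interpolation shows that $P_\delta$ is equicontinuous on compact sets which avoid the origin.

Along a subsequence, $P_\delta\to P$ uniformly on such sets, and $\eta_\delta\to\eta$ narrowly. By \eqref{Pest} and dominated convergence,
\[
\int_{-1}^1\sup_x|P_\delta-P|\,dt\to0,\qquad P=-2\alpha\bar h\log\log\frac1{|t|+|x|}+O(1)\quad\text{near the origin}.
\]
So the potential part of the action converges uniformly over all paths. The least action between two given points converges uniformly as well, and its limit is continuous. Each path in the support of $\eta$ is a uniform limit of minimizers for $P_\delta$. By lower semicontinuity of the kinetic energy, it is a minimizer for $P$. The density of $\eta$ is a constant multiple of $e^{\kappa P}$, which is positive and of class $C^{10}$ at $t=\pm1$.

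Finally, we rescale the torus to unit size and $[-1,1]$ to $[0,T]$. This multiplies $P$ by $4/(LT)^2$. In higher dimension, we add coordinates which are uniformly distributed and at rest; the paths remain minimizing. For $\kappa=0$, Lemma \ref{verif}(i) gives Theorem \ref{main}. For $\kappa>\kappa_0$, Lemma \ref{verif}(ii) applies with $\vep=4/(\kappa L^2T^2)$, and this covers all small values of $\vep T^2$. We obtain Theorem \ref{main2}. In both theorems $A$ has the sign of $\bar h$, which is given by Lemma \ref{profile}(a).
\end{proof}

\begin{remark}
A minimizer with bounded speeds cannot have a power-like singularity of the pressure. Indeed, \eqref{press} gives $-\Delta p=\dv\dv R$ with $R$ bounded, so $p(t)$ is bounded in $BMO$. Theorem \ref{main} shows that minimality does not improve this to $L^\infty$.
\end{remark}

\begin{remark}\label{diffeo}
By \cite[Theorem 2]{Ba1}, $\nabla p$ depends continuously on $\gamma$, from the narrow topology to distributions. Moreover, the couplings induced by smooth volume preserving diffeomorphisms are dense among couplings with uniform marginals; the proof in \cite{BG}, through permutations of small cubes, applies to the torus. Theorem \ref{main} therefore implies that, for $d\ge3$, no interior bound on the spatial oscillation of the pressure holds uniformly over such smooth data.
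\end{remark}

\appendix
\section{Appendix: proof of Lemma \ref{aver}}

By mollification we may assume that $E$ is smooth in $z$. We fix a small $a>0$ and write $U\lesssim U'$ for $|U|\le Cb^{Na}U'$, where $N$ is an absolute integer. This notation absorbs powers of $\log b$. At the end we choose $a$ with $Na\le\frac12$, and then $\nu_0$ small depending on $a$. All pointwise bounds are meant for $1/b\le\sigma\le1$.

\medskip
\textbf{Step 1. Trajectories with prescribed endpoints.}
The Green function $G(\sigma,\sigma')=\min(\sigma,\sigma')(1-\max(\sigma,\sigma'))$ satisfies
\[
\int_0^1G(\sigma,\sigma')\,(\sigma')^{\tau-2}\,d\sigma'=\frac{\sigma^\tau-\sigma}{\tau(1-\tau)}\le C_\tau\,\sigma^\tau(1-\sigma),\qquad0<\tau<1 .
\]
Since $|\nabla E|\le\nu\sigma^{-2}$, a contraction argument with the weight $\sigma^{1/2}$ shows that the equation for $Z$ has a unique solution with $Z(0)=w/b$ and $Z(1)=\xi$. This solution is smooth in $(\lambda,w,\xi)$. Changing variables from $v$ to $\xi$, we obtain
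\begin{equation}\label{Mformula}
M_\lambda(\xi)=\int\varphi(w,Z'(0))\,\vartheta(Z'(1))\,\det\nabla_\xi Z'(0)\,dw,
\end{equation}
where
\[
Z'(0)=\xi-\frac wb-\lambda\int_0^1(1-\sigma)E(\sigma,Z)\,d\sigma,\qquad Z'(1)=\xi-\frac wb+\lambda\int_0^1\sigma E(\sigma,Z)\,d\sigma .
\]
Consider the linearized problem
\begin{equation}\label{bvp}
-Y''+\lambda\nabla E(\sigma,Z)Y=\phi,\qquad Y(0)=Y(1)=0,
\end{equation}
with $\phi=0$ for $\sigma<1/b$. Using the weights $\sigma^{1-a}$ and $\sigma^a$, we find
\begin{equation}\label{res}
\phi\lesssim\sigma^{-1}\ \Longrightarrow\ Y\lesssim\sigma(1-\sigma),\qquad\qquad\phi\lesssim\sigma^{-2}\ \Longrightarrow\ Y\lesssim1-\sigma .
\end{equation}

Let $Z^0=(1-\sigma)w/b+\sigma\xi$, and let $\partial$ denote derivatives in $(\lambda,w,\xi)$. Each derivative of $Z-Z^0$ solves \eqref{bvp}. Its source is a sum of terms $\nabla^iE(\sigma,Z)$ applied to $i$ derivatives of $Z^0$ or lower order derivatives of $Z$. As $|\nabla^iE|\le\nu\sigma^{-1-i}$ and $|\partial Z^0|\le C\sigma$, induction gives
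\begin{equation}\label{dZ}
\partial^j(Z-Z^0)\lesssim\nu\,\sigma(1-\sigma),\qquad j\le10 .
\end{equation}
Taking differences, the same bound holds for the $C^{1/2}$ norm in $\xi$. It holds with $\nu^2$ in place of $\nu$ if two of the derivatives are in $\lambda$.

In the same way, since $G(\sigma',\sigma)\le\sigma'(1-\sigma)$, the Green matrix $\mathcal G$ of \eqref{bvp} satisfies $\partial^j\mathcal G(\sigma',\sigma)\lesssim\sigma'(1-\sigma)$ for $j\le9$. The second implication in \eqref{res} gives
\begin{equation}\label{J}
\nabla_wZ=\frac{1-\sigma}b\,\tilde J,\qquad\partial^j\tilde J\lesssim1\quad(j\le9).
\end{equation}
Finally, Lemma \ref{ricc} with $s=1/b$ shows that $\tilde J=J(\sigma)J(0)^{-1}$ and $|\tilde J^{-1}|\le\exp\int_0^1|S|\le(1+b)^{C\nu}$. Hence $\tilde J^{-1}\lesssim1$.

\medskip
\textbf{Step 2. Structure of the derivatives.}
Let $n\in\{0,2\}$ and $j\le11$, and expand $\partial_\lambda^n\partial_\xi^jM_\lambda$ from \eqref{Mformula}. Whenever a derivative of $Z$ of order larger than $10$ appears, we replace it with the integral of $\mathcal G$ against its source. We repeat this until no such derivative is left. The result is a finite sum of multiple integrals, in which each factor $\nabla^iE(\sigma,Z)$ is applied to $i$ derivatives of $Z(\sigma)$.

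We call a term \emph{regular} if all its factors have $i\le10$. By Step 1, a regular term is $\lesssim\nu^2$ in $C^{1/2}$ when $n=2$. When $n=0$, the sum of the regular terms differs from $\partial_\xi^jM_0$ by $\lesssim\nu$ in $C^{1/2}$. If $j\le2$, all terms are regular.

Any other term contains a factor $\nabla^{10+l}E$ with $l\ge1$. Counting the derivative in the determinant, at most $12+n$ derivatives fall on $Z'(0)$, and at most $11+n$ on $Z'(1)$. So $l\le n+2$, and the rest of the term involves only derivatives of $E$ and $Z$ of order at most $4$. Set $u_\sigma(z):=\sigma^{11}\nabla^{10}E(\sigma,\sigma z)$, so that $[u_\sigma]_{1/2}\le\nu$. We claim that the term has the form
\begin{equation}\label{sing}
\int_{1/b}^1(1-\sigma)^{l-1}I_\sigma(\xi)\,\frac{d\sigma}\sigma,\qquad I_\sigma(\xi):=\int\Theta(\sigma,w,\xi)\,(\nabla^lu_\sigma)\Big(\frac{Z(\sigma)}\sigma\Big)\,dw,
\end{equation}
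where $\Theta$ is supported in $|w|\le4$, and its derivatives in $(w,\xi)$ of order at most $5$ are $\lesssim1$.

Indeed, each of the $10+l$ arguments of $\nabla^{10+l}E$ contributes a factor $\sigma$, which accounts for the power of $\sigma$. By \eqref{dZ}, each argument other than a first derivative $\partial_\xi Z$ also contributes a factor $1-\sigma$. If the factor comes from $Z'(1)$, there are at most $11$ arguments $\partial_\xi Z$. If it comes from $Z'(0)$, there are at most $12$, but then the kernel, which is $1-\sigma$ or $\mathcal G(\cdot,\sigma)$, provides one more factor $1-\sigma$. This proves the claim.

If $n=2$, at most one derivative in $\lambda$ falls on the explicit $\lambda$ which multiplies $\nabla^{10+l}E$. So in this case the bounds on $\Theta$ gain a factor $\nu$.

\medskip
\textbf{Step 3. Averaging.}
Let $s:=(1-\sigma)/(b\sigma)\in[0,1]$. By \eqref{J}, $\nabla_w(Z/\sigma)=s\tilde J$. We subtract from $u_\sigma$ its value at the point corresponding to $w=0$, and we integrate by parts $l$ times in $w$. For $\nabla_\xi I_\sigma$ we do it at most $l+1\le5$ times. This gives
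\[
I_\sigma\lesssim\nu s^{1/2-l},\qquad\nabla_\xi I_\sigma\lesssim\nu s^{-1/2-l}.
\]
Now $(1-\sigma)^ls^{-l}\le b^l$ and $|ds|/s=d\sigma/(\sigma(1-\sigma))$. Hence \eqref{sing} is $\lesssim\nu b^l$, and its increment between $\xi$ and $\xi'$ is
\[
\lesssim\nu b^l\int_0^\infty s^{1/2}\min\Big(1,\frac{|\xi-\xi'|}s\Big)\frac{ds}s=4\nu b^l|\xi-\xi'|^{1/2}.
\]
We have proved that
\[
\|M_1-M_0\|_{11}\lesssim\nu b^2,\qquad\|\partial_\lambda^2M_\lambda\|_{11}\lesssim\nu^2b^4,\qquad\|\partial_\lambda^2M_\lambda\|_2\lesssim\nu^2 .
\]
The first estimate, applied to $\lambda E$ with $\lambda\to0$, also bounds $\dot M$. The bound on $M_0$ is immediate from \eqref{Mformula}, and Taylor's formula in $\lambda$ completes the proof. \qed

\end{document}
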